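# Summation to the least term and Berry smoothing for arbitrary analytic differential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider any divergent power series solving an analytic differential system or an algebraic differential equation, with no assumption on rank, resonance or degeneracy. Away from finitely many rays, the truncation error is bounded by a constant times the largest of the first $L$ omitted terms, uniformly in the truncation order. The coefficients have a complete asymptotic expansion, and Berry's error-function law always holds, across Stokes curves that may be bent. On the exceptional rays least-term summation can fail, and we find the sharp exponent of the loss. As an application we answer questions of Bostan, Di Vizio and Raschel: for example, $\sum n^{n-1}t^n$ satisfies no algebraic differential equation with convergent coefficients.

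## 1. Introduction

Let $\hat y=\sum_{n\ge0}a_nx^{-n}$ be a divergent formal solution of a differential equation, and put $S_N(x)=\sum_{n<N}a_nx^{-n}$. Exponential asymptotics rests on three rules.

1. The error of $S_N$ is about the size of the first omitted term, so one should stop at the least term (Cauchy, Stokes).
2. The late coefficients behave like a factorial over a power (Dingle [D]).
3. Exponentially small terms switch on through an error function (Berry [Be]).

We determine the form in which these rules hold for all equations of the following two kinds.

- **(I)** Systems $y'=x^\rho f(1/x,y)$, where $\rho\in\mathbb Z$ and $f$ is holomorphic near $(0,a_0)$.
- **(II)** Scalar equations $F(x,y,y',\dots)=0$, where $F$ is a nonzero polynomial in $y$ and its derivatives over the field $K=\mathbb C(\{1/x\})$ of convergent Laurent series.

**Our only hypothesis is that $\hat y$ diverges.**

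### Previous results

For linear equations, versions of the rules were proved in rank one by McLeod [Mc], Olde Daalhuis and Olver [OO], and Olde Daalhuis [O1]. For higher rank see Hoeppner and Schäfke [HS]. Particular nonlinear equations are treated in [CK1, O2].

The most general nonlinear theorem I know is that of Costin and Kruskal [CK2]. It covers (I) with $\rho=0$ and with nonzero, nonresonant eigenvalues. They showed that on every ray some solution differs from the optimal truncation by the order of the least term, and they proved Berry's law. They suggested that, properly interpreted, Berry's law "might persist in many resonant cases", and treated one resonant equation heuristically.

For general equations one knows the Gevrey order (Maillet, Malgrange [Ma], Sibuya [S]) and multisummability (Braaksma [Br], Ramis and Sibuya [RS]). These give exponentially small errors, but do not compare the error with the terms of the series.

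Borinsky [Bo] and Liu, Liu and Xin [LLX] constrain the coefficients under the assumption that they already have regular factorial asymptotics. Stretched exponential factors in nonlinear problems were found formally by Trinh and Chapman [TC].

### Method

We use multisummability together with two classical tools: the Cauchy–Heine formula (see [I, BIS]) and van der Waerden's subtraction of a pole near a saddle. Three further steps remove the genericity assumptions. A convexity argument identifies the largest exponentials in any Stokes jump. An elimination argument limits the cancellation between them. Hermite interpolation then bounds the remainder by the actual omitted terms.

## 2. Results

"Near $d$" means in a sector $|\arg x-d|<\delta$, $|x|>R$, with branches fixed by taking $\arg x$ close to $d\in[0,2\pi)$. The degree of a polynomial in fractional powers of $x$ is its largest exponent. A *log-series* of step $1/p$, exponent $\beta\in\mathbb C$ and log-degree $m$ is a formal series
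$$x^\beta\sum_{l\ge0}x^{-l/p}\pi_l(\log x),$$
where the $\pi_l$ are polynomials of bounded degree, $\pi_0\ne0$ and $\deg\pi_0=m$. In case (I) the coefficients are vectors and $|\cdot|$ is the Euclidean norm.

Let $y(x)$ be the multisum of $\hat y$ in the direction $\arg x$ (see §3.2). It is a solution asymptotic to $\hat y$, holomorphic for large $x$ off finitely many rays. Near a direction $d$, its continuations from $\arg x>d$ and from $\arg x<d$ are denoted $y_{d+}$ and $y_{d-}$.

**Proposition 1 (modes).** *There are $k\in\mathbb Q_{>0}$, numbers $A'>A>0$, an integer $p\ge1$ with $\nu:=pk\in\mathbb N$, and a nonempty finite family of functions*
$$w_j=e^{-q_j}u_j\qquad(j\in J),$$
*each holomorphic near a direction $d_j$, with the following properties. Write $D=\{d_j\}$ and $J_d=\{j:d_j=d\}$.*

*(a) Each $q_j\in x^{1/p}\mathbb C[x^{1/p}]$ has leading term $A(xe^{-id_j})^k$. Each $u_j$ is asymptotic to a log-series of step $1/p$, exponent $\beta_j$ and log-degree $m_j$. The triples $(d_j,q_j,\beta_j\bmod p^{-1}\mathbb Z)$ are distinct.*

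*(b) Near every direction $d$,*
$$y_{d+}-y_{d-}=\sum_{j\in J_d}w_j+O(e^{-A'|x|^k}).$$

*(c) For $d\in D$ and any $c\in\mathbb C^{J_d}$, the equation has a solution near $d$ of the form*
$$y_c=y_{d-}+\sum_{j\in J_d}c_jw_j+O(e^{-A'|x|^k}).$$

**Theorem 2 (first omitted terms).** *There are $L$ and $R$ such that, for every $\delta>0$,*
$$|y(x)-S_N(x)|\le C_\delta\max_{N\le n<N+L}|a_nx^{-n}|$$
*for all $N\ge0$ and all $x$ with $|x|\ge R$ and $\operatorname{dist}(\arg x,D)\ge\delta$.*

On a singular ray outside $D$, either lateral sum may be used. Since $N$ is arbitrary, one may stop at the least block of $L$ terms. The bound has the right order, because $|a_nx^{-n}|\le|y-S_n|+|y-S_{n+1}|$. Divergence is essential: the convergent series $\sum x^{-n^2}$ satisfies an equation (II), by a theorem of Jacobi, and violates the conclusion.

Put
$$G_n=\Gamma(n/k)A^{-n/k},\qquad \tau_n=\big(n/(kA)\big)^{1/k}.$$

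**Theorem 3 (late terms).** *For some $\eta>0$,*
$$a_n=G_n\Big(\sum_{j\in J}e^{ind_j+P_j(n)}U_j(n)+O(e^{-\eta n})\Big).\tag{1}$$
*Here $P_j\in n^{1/\nu}\mathbb C[n^{1/\nu}]$ has degree less than $1$, and $U_j$ is asymptotic to a log-series in $n$ of step $1/\nu$, exponent $\beta_j/k$ and log-degree $m_j$.*

*Let $E_n$ be the eventually largest of the sequences*
$$E_n^{(j)}=G_n\,e^{\operatorname{Re}P_j(n)}\,n^{\operatorname{Re}\beta_j/k}(\log n)^{m_j}.$$
*Then*
$$0<\limsup_{n\to\infty}|a_n|/E_n<\infty,\tag{2}$$
*and there is $C_0$ such that, for all large $n$,*
$$\max_{0\le l<|J|}|a_{n+l}|/E_{n+l}\ge n^{-C_0}.\tag{3}$$

Thus divergent solutions of nonlinear equations have the same type of asymptotics as solutions of linear recurrences with polynomial coefficients [BT].

By (2), the envelope $E_n$ is determined by the coefficients. Call $j$ *leading* if $E^{(j)}=E$. Individual coefficients may vanish, so we define the *least term* at radius $r$ by
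$$E^*(r)=\min_{n\ge2}E_nr^{-n},$$
and let $N(r)$ be a minimizing integer. Then $N(r)\sim kAr^k$ and $E^*(r)=e^{-(A+o(1))r^k}$.

Let $t_j(n)\sim e^{id_j}\tau_n$ solve $tq_j'(t)=n$. As $n$ runs through large real numbers, $t_j(n)$ traces the *Stokes curve*
$$xq_j'(x)>0,$$
which we write as $\arg x=\theta_j(|x|)$. Define $\zeta_j=\zeta_j(x,N)$ by
$$\zeta_j^2=N\log\frac{x}{t_j(N)}-q_j(x)+q_j(t_j(N)),$$
taking the branch that is holomorphic in $x$ and close to $-i\sqrt{kN/2}\,\log(x/t_j(N))$.

**Theorem 4 (Berry's law).** *Let $d\in D$. There is $\delta>0$ such that, uniformly for large $N$ and $|\log(xe^{-id}/\tau_N)|\le\delta$,*
$$S_N(x)=y_{d-}(x)+\sum_{j\in J_d}\frac{1+\operatorname{erf}\zeta_j}{2}\,w_j(x)+O\big(E_N|x|^{-N}\big).\tag{4}$$
*Suppose $j$ is leading, $|x|=r$, $N=N(r)+O(1)$, and $\arg x=\theta_j(r)+\Omega/\sqrt{kN}$ with $\Omega$ bounded. Then the error in (4) is $O(E^*(r))$, while*
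$$\zeta_j=\Omega/\sqrt2+o(1),\qquad |w_j(x)|\asymp\sqrt N\,E^*(r).$$

For the resonant example $y''+2y'+(1+m^2/x)y=1/x$ of [CK2], the exponents are $q_\pm=x\mp2im\sqrt x$. The Stokes curves are therefore $\theta_\pm(r)\sim\pm m/\sqrt r$, which explains the splitting found there heuristically.

**Theorem 5 (the exceptional rays).** *Let $N=N(r)+O(1)$.*

*(a) For every direction $d$ there is a solution $\tilde y\sim\hat y$ such that, on the ray $x=re^{id}$,*
$$\tilde y(x)-S_N(x)=O\big(\sqrt N\,E^*(r)\big).$$
*The factor $\sqrt N$ can be dropped if $d\notin D$, or if $q_j$ is real on the ray for every leading $j\in J_d$.*

*(b) The exponent $1/2$ cannot be lowered. For each rational $\kappa\in(0,\frac12)$ there is a linear equation with polynomial coefficients, and a divergent formal solution with $|a_n|\asymp E_n$, such that every solution $\tilde y$ on the positive axis satisfies*
$$\limsup_{r\to\infty}\frac{|\tilde y(r)-S_N(r)|}{N^\kappa E^*(r)}>0.$$

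In the setting of [CK2] the $q_j$ are linear, so (a) recovers their bound for $\hat y$. Part (b) shows that this bound fails for general equations.

**Corollary 6.** *Let $\sum a_nt^n$ be divergent and differentially algebraic over $\mathbb C(\{t\})$. Then the gaps between its nonzero coefficients are bounded, and*
$$0<\limsup_{n\to\infty}\frac{|a_n|}{n!^{\,s}\mu^ne^{P(n)}n^\alpha(\log n)^m}<\infty$$
*for some $s\in\mathbb Q_{>0}$, $\mu>0$, $\alpha\in\mathbb R$ and $m\in\mathbb Z_{\ge0}$. Here $P$ is a finite real combination of powers $n^\kappa$ with $\kappa\in\mathbb Q\cap(0,1)$.*

*If the $a_n$ are algebraic numbers and the series is differentially algebraic over $\mathbb C(t)$, then $\mu$, $\alpha$ and the coefficients of $P$ are algebraic.*

The algebraicity of $\mu$ was proved in [LLX] for positive rational $a_n$ such that $a_{n+1}/(na_n)$ has a finite positive limit.

**Corollary 7.** *The following series are differentially transcendental over $\mathbb C(\{t\})$.*

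*(a) The generating series $\sum_{n\ge1}n^{n-1}t^n$ of labelled rooted trees.*

*(b) The series $\sum b_nt^n$ defined by*
$$\sum b_n\frac{t^n}{n!}=\Big(\frac{t}{\log(1+t)}\Big)^{a}(1+t)^\xi,\qquad \xi\in\mathbb C,\quad a\in\mathbb R\setminus\mathbb Z_{\le0}.$$

The $b_n$ are the Narumi polynomials, and for $a=1$ the Bernoulli polynomials of the second kind. These examples were posed as open in [BDR]. Over the smaller field $\mathbb C(t)$, part (a) also follows from [LLX] and the transcendence of $e$. That argument does not apply over $\mathbb C(\{t\})$.

## 3. Preliminaries

### 3.1. Reduction of (II) to (I)

This reduction is standard. Let $\vartheta=x\,d/dx$. Choose an equation $F_0(y,\vartheta y,\dots,\vartheta^my)=0$ for $\hat y$, with coefficients holomorphic at infinity, of least order $m$ and then of least degree in $\vartheta^my$. Series algebraic over $K$ converge, so $m\ge1$.

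By minimality, the separant $\partial_mF_0$ and the leading coefficient of $F_0$ in $\vartheta^m y$ do not vanish at $\hat y$. By Ritt's division algorithm, a product of their powers times $F$ lies in the differential ideal of $F_0$. Hence every solution of $F_0=0$ asymptotic to $\hat y$ also solves $F=0$.

Let $b$ be the order of vanishing of $\partial_mF_0(\hat y)$, and take $M>2b$. Substitute
$$\vartheta^ly=\vartheta^lS_{M+1}+x^{-M}Y_l\quad(0\le l\le m),\qquad Y_m=x^bZ.$$
Then $x^MF_0$ is holomorphic in $(1/x,Y_0,\dots,Y_{m-1},Z)$, vanishes at the origin, and has nonzero $Z$-derivative there. Solving for $Z$ turns the equations
$$\vartheta Y_l=MY_l+Y_{l+1}\qquad(0\le l<m)$$
into a system (I) for $Y=(Y_0,\dots,Y_{m-1})$.

These equations also show that a nonzero formal solution of the linearized system has nonzero first coordinate. It therefore suffices to prove Proposition 1 for systems, provided each $w_j$ is asymptotic to a formal solution of the linearized system. Our construction has this property. Sections 5–7 then apply to both cases at once.

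For the rest of §§3–4, write the system as $Y'=\mathcal F(x,Y)$, with formal solution $\hat Y$, and put $\hat B=\partial_Y\mathcal F(x,\hat Y)$.

### 3.2. Two cited theorems

**Fact A (Hukuhara–Turrittin; [W, §19], [PS, Ch. 3]).** The system $X'=\hat BX$ has a formal fundamental matrix $\hat Hx^\Lambda e^{-Q}$. Here $\hat H$ is invertible over $\mathbb C((x^{-1/p}))$, $Q$ is diagonal with entries in $x^{1/p}\mathbb C[x^{1/p}]$, and $\Lambda$ is a constant Jordan matrix commuting with $Q$. If $\hat B$ has algebraic coefficients, these data can be chosen algebraic.

If $B$ is holomorphic and asymptotic to $\hat B$ near a direction $\theta$, then $X'=BX$ has a fundamental matrix $Hx^\Lambda e^{-Q}$ near $\theta$ with $H\sim\hat H$.

Let $\mathcal A$ be the sheaf, on the circle of directions, of holomorphic functions with an asymptotic power series in $1/x$. Let $\mathcal A^\kappa$ be the subsheaf of functions that are locally $O(e^{-c|x|^\kappa})$ for some $c>0$, and put $\mathcal A^\infty=0$.

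**Fact B (multisummability [Br, RS], in the formulation of [MR]).** There are levels $0<k_1<\dots<k_s<k_{s+1}=\infty$ and a unique global section $Y^{[0]}$ of $\mathcal A/\mathcal A^{k_1}$ with expansion $\hat Y$, such that the following holds for all but finitely many directions $\theta$. There are unique sections $Y_\theta^{[l]}$ of $\mathcal A/\mathcal A^{k_{l+1}}$ on the closed arcs $|\arg x-\theta|\le\pi/(2k_l)$, for $1\le l\le s$, each congruent to the preceding one modulo $\mathcal A^{k_l}$. The multisum is $Y_\theta^{[s]}$.

We use the following standard complements.

- The list of levels can be enlarged. We include the degrees of all nonzero entries of $Q$.
- If $k_1\le1/2$, one first substitutes a power of a new variable for $x$. The sums descend by uniqueness, and Lemma 9 below is unaffected.
- By uniqueness, the sections glue as $\theta$ moves between consecutive singular directions.
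- The defects $(Y_\theta^{[l]})'-\mathcal F(x,Y_\theta^{[l]})$ form such a chain for the zero series. By uniqueness, $Y_\theta^{[l]}$ therefore solves the system modulo $\mathcal A^{k_{l+1}}$.

### 3.3. Linear estimates

If $Y_1,Y_2\sim\hat Y$ near $\theta$, then
$$\mathcal F(x,Y_1)-\mathcal F(x,Y_2)=B(Y_1-Y_2),\qquad B=\int_0^1\partial_Y\mathcal F\big(x,Y_2+t(Y_1-Y_2)\big)\,dt\sim\hat B.\tag{5}$$

For a solution $X=Hx^\Lambda e^{-Q}c$ of $X'=BX$, say that an entry $q$ of $Q$ *occurs* in $X$ if the corresponding coordinate of $c$ is nonzero. Both $Hx^\Lambda$ and its inverse grow at most polynomially, so
$$|x|^{-C}\max_{q\text{ occurs}}|e^{-q}|\le|X|\le|x|^C\max_{q\text{ occurs}}|e^{-q}|.\tag{6}$$
If $X$ is bounded near $\theta$, the leading term of each nonzero occurring $q$ has nonnegative real part on an open arc about $\theta$. It then has positive real part on that arc.

**Lemma 8.** *Let $B\sim\hat B$ near $\theta$, let $\kappa>0$, and let $0<c'<c$. There are arbitrarily narrow and arbitrarily distant regions $V$, each containing a sector about $\theta$, and linear operators $\mathcal T$ on holomorphic functions in $V$, such that*
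$$(\mathcal Tg)'=B\,\mathcal Tg+g,\qquad\|\mathcal Tg\|_{c'}\le C\|g\|_c,\qquad\text{where }\ \|g\|_c=\sup_Ve^{c|x|^\kappa}|g(x)|.$$
*The constant $C$ stays bounded as $V$ recedes to infinity.*

*Proof.* Rotate so that $\theta=0$. Choose $c''\in(c',c)$ such that $\psi=q-c''x^\kappa$ is nonzero for every entry $q$ of $Q$. Put $\xi=x^b$, with $b$ larger than the degrees of all the $\psi$. Let $V$ be the region $|\arg(\xi-\xi_0)|<\delta$, with $\delta$ small and $\xi_0>0$ large.

For each $\psi$ we have $d\psi/d\xi\sim\gamma\xi^{-\mu}$ with $\gamma\ne0$ and $0<\mu<1$. We reach $x\in V$ by a straight path in the $\xi$-plane:

- from $\xi_0$, if $\operatorname{Re}\gamma>0$;
- from infinity along $\xi+\mathbb R_+$, if $\operatorname{Re}\gamma<0$;
- from infinity along $\xi+e^{\pm i\delta}\mathbb R_+$, if $\gamma=\pm i|\gamma|$.

In each case $\operatorname{Re}\psi(t)\le\operatorname{Re}\psi(x)$ along the path. In the last case this uses $|\mu\arg\xi|\le\mu\delta<\delta$.

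Put $\tilde g=x^{-\Lambda}H^{-1}g$. Define $\mathcal Tg$ as $Hx^\Lambda$ applied to the vector whose $l$th coordinate is
$$e^{-q(x)}\int^xe^{q(t)}\tilde g_l(t)\,dt=e^{-c''x^\kappa}\int^xe^{\psi(t)-\psi(x)}e^{c''t^\kappa}\tilde g_l(t)\,dt,\qquad q=Q_{ll}.$$
The last integrand is $O(\|g\|_ce^{-\eta|t|^\kappa})$ for some $\eta>0$, so the integral is $O(\|g\|_c)$. For small $\delta$ we also have $Hx^\Lambda e^{-c''x^\kappa}=O(e^{-c'|x|^\kappa})$. ∎

## 4. Proof of Proposition 1

For a bounded holomorphic function $X$ on a sector, its *indicator of order $\kappa$* is
$$h(\theta)=\limsup_{r\to\infty}r^{-\kappa}\log|X(re^{i\theta})|.$$

**Lemma 9.** *If $\Delta=Y_{d+}-Y_{d-}\ne0$, there are $\kappa_d,A_d>0$ such that the indicator of $\Delta$ of order $\kappa_d$ equals $-A_d\cos\kappa_d(\theta-d)$ for $\theta$ close to $d$.*

*Proof.* The glued sections from the two sides of $d$ are both defined on the open arc $I_l=\{|\theta-d|<\pi/(2k_l)\}$. Take the least $l$ for which their difference $\Xi$ is nonzero on $I_l$, and put $\kappa=k_l$. Then $\Xi$ is a section of $\mathcal A^\kappa/\mathcal A^{k_{l+1}}$, represented near $d$ by $\Delta$. Its indicator $h:I_l\to[-\infty,0)$ of order $\kappa$ does not depend on the local representatives.

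By the Phragmén–Lindelöf theorem, $h(\theta)/\cos\kappa(\theta-d)$ is a locally convex function of $\tan\kappa(\theta-d)$. This variable ranges over all of $\mathbb R$, and a convex function on $\mathbb R$ that is bounded above is constant. So the lemma holds unless $h\equiv-\infty$.

Suppose $h\equiv-\infty$, and fix $\theta\in I_l$. By Fact B and (5), a representative of $\Xi$ near $\theta$ satisfies $\Xi'=B\Xi+g$ with $g\in\mathcal A^{k_{l+1}}$. By Lemma 8 we can change the representative so that $g=0$. (If $l=s$, this is already so.)

By (6), every $q$ occurring in $\Xi$ has degree greater than $\kappa$, hence at least $k_{l+1}$. Its leading term has positive real part at $\theta$. Thus $\Xi\in\mathcal A^{k_{l+1}}$ near every $\theta\in I_l$, contradicting the choice of $l$. ∎

Some jump is nonzero, since otherwise the multisum would be holomorphic at infinity and $\hat Y$ would converge. Define
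$$k=\min_d\kappa_d,\qquad A=\min\{A_d:\kappa_d=k\},\qquad D=\{d:\kappa_d=k,\ A_d=A\}.$$

**Parts (a) and (b).** By (5), each nonzero jump $\Delta$ solves a linear system $X'=BX$. Compare (6) with Lemma 9. No $q$ of degree below $\kappa_d$ occurs in $\Delta$. Those of larger degree contribute $O(e^{-C|x|^{\kappa_d}})$ near $d$, for every $C$.

If an occurring $q$ has leading term $\lambda(xe^{-id})^{\kappa_d}$, then
$$\operatorname{Re}\big((\lambda-A_d)e^{i\varphi}\big)\ge0\quad\text{for all small real }\varphi.$$
Hence $\lambda=A_d$ or $\operatorname{Re}\lambda>A_d$. Since $h(d)=-A_d$, the first alternative occurs.

It follows that, for some $A'\in(A,\frac32A)$, every jump with $d\notin D$ is $O(e^{-A'|x|^k})$ near $d$. For $d\in D$, the same holds after removing from $\Delta=Hx^\Lambda e^{-Q}c$ the columns whose $q$ has leading term $A(xe^{-id})^k$.

Group these columns according to $q$ and the eigenvalue of $\Lambda$ modulo $p^{-1}\mathbb Z$. Let the $w_j$ be the nonzero sums over the groups. Each solves $X'=BX$ and is asymptotic to a nonzero formal solution, which is $e^{-q_j}$ times a log-series. Since $k=\deg q_j$, we have $pk\in\mathbb N$. This proves (a) and (b).

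**Part (c).** Put $X=\sum c_jw_j$. The function $Y_{d-}+X+Z$ is a solution if $Z=\mathcal T\mathcal N(X+Z)$, where
$$\mathcal N(U)=\mathcal F(x,Y_{d-}+U)-\mathcal F(x,Y_{d-})-BU.$$
We have $\mathcal N(0)=0$ and $\partial_U\mathcal N=O\big(|x|^\rho(|U|+|\Delta|)\big)$. In a narrow sector, $X$ and $\Delta$ are $O(e^{-0.9A|x|^k})$.

Apply Lemma 8 with $\kappa=k$, $c'=1.5A$ and $c=1.6A$. On the unit ball of $\|\cdot\|_{c'}$, both the size and the Lipschitz constant of $Z\mapsto\mathcal T\mathcal N(X+Z)$ tend to zero as $V$ recedes. The contraction principle gives $Z$. ∎

## 5. Proof of Theorem 3

### 5.1. Integral representations

Put $R_N=y-S_N$. Apply Cauchy's formula to $y$ on $|t|>R_0$, with $R_0$ large, cut along the singular rays:
$$y(x)=a_0-\frac1{2\pi i}\oint_{|t|=R_0}\frac{y(t)\,dt}{t-x}+\sum_d\frac1{2\pi i}\int_{R_0e^{id}}^{\infty e^{id}}\frac{y_{d+}(t)-y_{d-}(t)}{t-x}\,dt.$$
Insert Proposition 1(b) and the identity
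$$\frac1{t-x}=-\sum_{n=1}^{N-1}\frac{t^{n-1}}{x^n}-\frac{t^{N-1}x^{-N}}{1-t/x}.$$
For some $\eta>0$, and uniformly for $|x|\ge2R_0$, this gives
$$a_n=-\frac1{2\pi i}\sum_j\int w_j(t)t^{n-1}\,dt+O(e^{-\eta n}G_n),\tag{7}$$
$$x^NR_N(x)=-\frac1{2\pi i}\sum_j\int\frac{w_j(t)t^{N-1}}{1-t/x}\,dt+O(e^{-\eta N}G_N).\tag{8}$$
The $j$th integral runs from $R_0e^{id_j}$ to infinity.

To check the uniformity, consider a part of a jump that is $O(e^{-A'|t|^k})$. Turn its ray away from $x$ by a small fixed angle, so that $|1-t/x|$ is bounded below. Its contribution is then $O(\Gamma(N/k)A'^{-N/k})$. Arcs of $|t|=R_0$ contribute $O(R_0^N)$.

Formula (8) also holds for $y_{d-}-S_N$ near $d$, if the paths for $j\in J_d$ pass on the counterclockwise side of $x$.

### 5.2. The saddle point

Fix $j$ and drop the subscript. Write $q=\sum c_\kappa x^\kappa$, $\omega=e^{id}$ and $\varepsilon=n^{-1/\nu}$. By the implicit function theorem,
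$$t(n)=\omega\tau_nz(\varepsilon),\qquad z\text{ analytic},\quad z(0)=1.$$
Therefore
$$\phi(n):=n\log t(n)-q(t(n))=n\big(\log\tau_n+id-\tfrac1k\big)+P(n)+\chi(\varepsilon),\tag{9}$$
where $\chi$ is analytic at $0$ and $P\in n^{1/\nu}\mathbb C[n^{1/\nu}]$ has degree less than $1$. This defines $P_j$.

Turn the ray of integration so that it passes through $t(n)$, and put $t=t(n)e^s$. Up to $O(R_0^n)$,
$$\int w(t)t^{n-1}dt=e^{\phi(n)}\int e^{-n\Phi(s,\varepsilon)}u(t(n)e^s)\,ds,$$
where
$$\Phi(s,\varepsilon)=\sum_\kappa\frac{c_\kappa t(n)^\kappa}{n}\,(e^{\kappa s}-1-\kappa s).$$
The coefficients in this sum are analytic in $\varepsilon$. At $\varepsilon=0$ they equal $1/k$ for $\kappa=k$, and $0$ otherwise. For real $s$ and $0<\kappa\le k$ we have $0\le e^{\kappa s}-1-\kappa s\le e^{ks}-1-ks$. Hence, for large $n$ and along the whole path,
$$\operatorname{Re}\Phi\ge\frac{e^{ks}-1-ks}{2k},\qquad |u(t(n)e^s)|\le C\mathfrak m_ne^{C|s|},\tag{10}$$
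where $\mathfrak m_n=n^{\operatorname{Re}\beta/k}(\log n)^m$. Stirling's formula gives $G_n\sim\sqrt{2\pi k/n}\;\tau_n^ne^{-n/k}$, so
$$|e^{\phi(n)}|\,\mathfrak m_n\asymp\sqrt n\,E_n^{(j)}.\tag{11}$$

By (10), Laplace's method applies at $s=0$, uniformly in the analytic parameter $\varepsilon$, to each term of the expansion of $u$. A remainder $O(|t|^{-M})$ in $u$ contributes $O(n^{-1/2}\tau_n^{-M})$ to the $s$-integral. That integral is therefore asymptotic to $n^{-1/2}$ times a log-series of step $1/\nu$, with the same leading term as $\sqrt{2\pi/(kn)}\,u(t(n))$. Together with (7), (9) and Stirling's series, this proves (1).

We record one more estimate. Suppose $g$ is holomorphic on a fixed sector about $\arg z=d$ and satisfies $|g(z)|\le|z-\omega|^M(1+|z|)^{M'}$ there. On our path, $|t/\tau_n-\omega|\le C(\varepsilon+|s|)e^{|s|}$. Thus (10) and (11) give
$$\int w(t)t^{n-1}g(t/\tau_n)\,dt=O\big((\varepsilon+n^{-1/2})^ME_n\big)=O\big(n^{-M/(2\nu)}E_n\big).\tag{12}$$

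### 5.3. Distinct modes have distinct types

Call $(e^{id_j},P_j,\beta_j/k\bmod\nu^{-1}\mathbb Z)$ the *type* of $j$. We claim that the types are distinct. By Proposition 1(a), it suffices to show that $d_j=d_{j'}$ and $q_j\ne q_{j'}$ imply $P_j\ne P_{j'}$.

Let $q_{j'}-q_j\sim cx^\kappa$, with $c\ne0$ and $\kappa>0$. Form $\phi$ for $q_j+\lambda(q_{j'}-q_j)$, where $0\le\lambda\le1$. Since $t(n)$ is a critical point,
$$\partial_\lambda\phi=-(q_{j'}-q_j)(t(n))\sim-c(\omega\tau_n)^\kappa,$$
uniformly in $\lambda$. So $\phi_{j'}-\phi_j$ is unbounded, and (9) proves the claim.

### 5.4. Proof of (2)

By (1),
$$\frac{a_n}{E_n}=\sum_{j\text{ leading}}\gamma_je^{ind_j+i\psi_j(n)}+o(1),\qquad\psi_j(n)=\operatorname{Im}P_j(n)+\frac{\operatorname{Im}\beta_j}{k}\log n,$$
with $\gamma_j\ne0$. By §5.3, the pairs $(d_j,\psi_j)$ are distinct.

A cross term in the squared norm of this sum is a multiple of $\omega^ne^{i\psi(n)}$, with $\psi=\psi_j-\psi_{j'}$ and $(\omega,\psi)\ne(1,0)$. The function $e^{i\psi(u)}/u$ has bounded variation on $[1,\infty)$. Hence the sums $\sum_{n\le X}\omega^ne^{i\psi(n)}/n$ are bounded:

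- if $\omega\ne1$, by summation by parts;
- if $\omega=1$, by comparison with the integral and integration by parts, since $1/(u\psi'(u))$ is eventually bounded and monotone.

Consequently
$$\frac1{\log X}\sum_{2\le n\le X}\frac{|a_n|^2}{nE_n^2}\longrightarrow\sum_j|\gamma_j|^2>0,$$
which proves (2).

### 5.5. Proof of (3)

Fix a leading $j_0$ and put $P_*=\operatorname{Re}P_{j_0}$. In the vector case, pass to a coordinate in which $U_{j_0}$ has nonzero expansion. Call a sequence *negligible* if it is $O(n^{-M}e^{P_*(n)})$ for every $M$.

Modulo negligible sequences, $a_n/G_n$ is a sum of between $1$ and $|J|$ terms of distinct types, each of the form
$$g(n)=\omega^ne^{P(n)}n^\alpha v(n),\qquad\operatorname{Re}P=P_*.\tag{13}$$
Here $v$ is asymptotic to a nonzero element of the field $\mathbb C(\log n)((n^{-1/\nu}))$.

The ratio $r_g(n)=g(n+1)/g(n)$ is bounded and has an expansion in the same field. Moreover
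$$r_g(n)=\omega\exp\big(P(n+1)-P(n)+\alpha'/n+o(1/n)\big),\qquad\alpha'\equiv\alpha\pmod{\nu^{-1}\mathbb Z}.$$
If $g$ and $\tilde g$ have different types, $r_{\tilde g}-r_g$ is therefore not $o(1/n)$, and so it has a nonzero expansion.

Consider the operator $b(n)\mapsto b(n+1)-r_g(n)b(n)$. It annihilates $g$ and preserves negligible sequences. It sends each other term $\tilde g$ to $(r_{\tilde g}-r_g)\tilde g$, which again has the form (13), with the same type as $\tilde g$.

After at most $|J|-1$ such steps, exactly one term (13) remains. Its modulus is at least $n^{-C}e^{P_*(n)}$. Up to a negligible error, it is a combination of $a_{n+l}/G_{n+l}$, $0\le l<|J|$, with bounded coefficients. This proves (3). ∎

## 6. Proof of Theorem 2

Choose an integer $M\ge\max(1,2\nu C_0)$, and then $L\ge\max(|J|,M|D|)$. By (3), we may also assume that any $L$ consecutive coefficients include a nonzero one.

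For $N$ in a bounded range, the theorem follows from $y\sim\hat y$. Indeed, if $a_n$ is the first nonzero coefficient with $n\ge N$, then $R_N=R_n=O(|x|^{-n})$.

Now let $N$ be large. Put $\tau=\tau_N$ and
$$W=\max_{0\le l<L}|a_{N+l}|\,\tau^{-l}.$$
For fixed $l$ we have $G_{N+l}\sim\tau^lG_N$ and $E_{N+l}\sim\tau^lE_N$. Hence (3) gives
$$N^{-C_0}E_N=O(W),\qquad e^{-\eta N}G_N=O(W).\tag{14}$$
Define the linear functional
$$\mathcal I[g]=-\frac1{2\pi i}\sum_j\int w_j(t)t^{N-1}g(t/\tau)\,dt.$$
By (7) and (14), $\mathcal I[z^l]=O(W)$ for $0\le l<L$.

We may assume that $\delta$ is small. For $h\in\{0,L\}$, put
$$g(z)=\frac{z^h}{1-\tau z/x}.$$
On the sectors $|\arg z-d|\le\delta/2$, $d\in D$, we have $|g(z)|\le|z|^h/\sin(\delta/2)$, whatever the value of $\tau/|x|$.

Let $\Pi$ be the polynomial of degree less than $M|D|$ such that $g-\Pi$ vanishes to order $M$ at every point $e^{id}$, $d\in D$. By Cauchy's estimates, the coefficients of $\Pi$ are bounded in terms of $\delta$. By Taylor's theorem, on each of the sectors,
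$$|g(z)-\Pi(z)|\le C_\delta|z-e^{id}|^M(1+|z|)^L.$$
Since $\deg\Pi<L$, we have $\mathcal I[\Pi]=O(W)$. By (12) and (14), we also have $\mathcal I[g-\Pi]=O(W)$. Formula (8), with $N+h$ in place of $N$, now gives
$$|R_{N+h}(x)|\le C_\delta\,|x|^{-N}(\tau/|x|)^h\,W.\tag{15}$$

If $|x|\le\tau$, use (15) with $h=0$ and the inequality $\tau^{-l}\le|x|^{-l}$.

If $|x|>\tau$, write
$$R_N=\sum_{l<L}a_{N+l}x^{-N-l}+R_{N+L}.$$
Use (15) with $h=L$ and the inequality $(\tau/|x|)^L\tau^{-l}\le|x|^{-l}$.

In both cases $|R_N|\le C_\delta\max_{l<L}|a_{N+l}x^{-N-l}|$. ∎

## 7. Proofs of Theorems 4 and 5

### 7.1. Berry's law

Use (8) for $y_{d-}$. For $j\notin J_d$ the kernel is bounded, and (12) with $M=0$ shows that the $j$th term is $O(E_N)$.

Fix $j\in J_d$, use the notation of §5.2 with $n=N$, and write $x=t(N)e^\sigma$. Up to $O(R_0^N)$, the $j$th term of (8) is
$$\frac{e^{\phi(N)}}{2\pi i}\int e^{-N\Phi(s,\varepsilon)}\frac{u(t(N)e^s)}{e^{s-\sigma}-1}\,ds.\tag{16}$$
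The path is real apart from a detour passing above $\sigma$.

For a small fixed $s_0$ and all large $N$, the function
$$v(s)=\sqrt{\Phi(s,\varepsilon)}=\sqrt{k/2}\;s\,\big(1+O(|s|+\varepsilon)\big)$$
is univalent on $|s|\le3s_0$. Choose $\delta$ so that $|\sigma|\le s_0/2$. By (10), the part of (16) with $|s|\ge s_0$ is exponentially small compared with $E_N$.

The difference
$$\frac{u(t(N)e^s)}{e^{s-\sigma}-1}-\frac{u(x)\,v'(s)}{v(s)-v(\sigma)}$$
is holomorphic on $|s|\le2s_0$. It is $O(\mathfrak m_N)$ on the boundary circle, and hence inside. Integrated along $[-s_0,s_0]$, it contributes $O(|e^\phi|\mathfrak m_NN^{-1/2})$ to (16). By (11), this is $O(E_N)$.

In the remaining integral take $v$ as the variable. Extend the path horizontally to $\pm\infty$, with an exponentially small error. For a path passing above $v_0$, the classical formula is
$$\frac1{2\pi i}\int_{-\infty}^{\infty}\frac{e^{-Nv^2}}{v-v_0}\,dv=-\frac{1+\operatorname{erf}\zeta}{2}\,e^{\zeta^2},\qquad\zeta=-i\sqrt N\,v_0.$$
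With $v_0=v(\sigma)$ we have $\zeta=\zeta_j$, and
$$\zeta_j=-i\sqrt{kN/2}\;\sigma\,\big(1+O(|\sigma|+\varepsilon)\big),\qquad w_j(x)=x^{-N}e^{\phi(N)+\zeta_j^2}u(x).\tag{17}$$
This proves (4). Since $|u(x)|\asymp\mathfrak m_N$, formulas (11) and (17) also give
$$|w_j(x)|\asymp\sqrt N\,E_N^{(j)}|x|^{-N}\,|e^{\zeta_j^2}|.\tag{18}$$

It remains to specialize to $N=N(r)+O(1)$. Differentiating (9) gives
$$\log t_j(n)=\phi'(n)=\log\tau_n+id_j+P_j'(n)+o(1/n).$$
For leading $j$, it follows that $E_{n+1}/E_n=|t_j(n)|(1+O(1/n))$. The minimality of $N(r)$ then gives
$$|t_j(N)|=r\big(1+O(1/N)\big),\qquad\arg t_j(N)=\theta_j(r)+O(1/N),\qquad E_Nr^{-N}\asymp E^*(r).$$
Hence
$$\sigma=i\big(\arg x-\theta_j(r)\big)+O(1/N).\tag{19}$$
The remaining assertions of Theorem 4 follow from (17)–(19). ∎

### 7.2. Proof of Theorem 5(a)

For $d\notin D$, apply Theorem 2 and the bound $|a_n|=O(E_n)$.

Let $d\in D$. For $j\in J_d$, put $c_j=1$ if $d>\arg t_j(N)$, and $c_j=0$ otherwise. Since $\arg t_j(N)$ is real analytic in $\varepsilon$, this choice is independent of $N$ for large $N$.

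By (17), $|\arg\zeta_j|\le3\pi/4$ when $c_j=1$. When $c_j=0$, either $\zeta_j=0$ or $|\arg(-\zeta_j)|\le3\pi/4$. The function $e^{\zeta^2}(1-\operatorname{erf}\zeta)$ is bounded on $|\arg\zeta|\le3\pi/4$. So (18) gives
$$\Big|\frac{1+\operatorname{erf}\zeta_j}{2}-c_j\Big|\,|w_j(x)|\le C\sqrt N\,E_N^{(j)}r^{-N}.\tag{20}$$
Take $\tilde y=y_c$ from Proposition 1(c). Since $e^{-A'r^k}=o(E^*(r))$, formula (4) gives the first bound.

Now suppose that $q_j$ is real on the ray for every leading $j\in J_d$. **In the refinement in Theorem 5(a), "leading" must be read in the wider sense $\operatorname{Re}P_j=P_*$**, that is, $E^{(j)}$ agrees with $E$ up to powers of $n$ and $\log n$. The derivation of (19) uses only this property.

For these $j$, the point $t_j(N)$ lies on the ray, so $\zeta_j=O(N^{-1/2})$ by (17) and (19). Choose $c_j=1/2$ for them. By (18), the left side of (20) is then $O(E^*(r))$. For every other $j$ we have $\sqrt N E_N^{(j)}=o(E_N)$, so (20) is already sufficient. ∎

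### 7.3. Proof of Theorem 5(b)

Let $p$ be the denominator of $\kappa$. For $\omega^p=1$ put $w_\omega(x)=\exp(-x+i\omega x^\kappa)$, and set
$$y(x)=\frac1{2\pi i}\int_0^\infty\frac{w_1(t)}{t-x}\,dt.$$

The monic differential operator with basis of solutions $(w_\omega)$ has coefficients in $\mathbb C(x^{1/p})$. They are invariant under the Galois group over $\mathbb C(x)$, and so they are rational. Clear denominators to obtain an operator $\mathcal L$.

The jump of $y$ across $\mathbb R_+$ is $w_1$, so $g=\mathcal Ly$ is holomorphic on $\mathbb C\setminus\{0\}$. Rotating the path shows that $g$ has polynomial growth at $0$ and at $\infty$. Hence $g$ is rational, and after multiplying $\mathcal L$ by a power of $x$ it is a polynomial. Our equation is $\mathcal L\tilde y=g$.

The expansion $\hat y$ of $y$ is a formal solution. Formulas (7) and (8) hold with the single mode $w_1$ and $k=A=1$. So $|a_n|\asymp E_n$, and (4) applies.

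The saddle equation is $t-i\kappa t^\kappa=N$, whence $\arg t(N)\sim\kappa N^{\kappa-1}$. At $x=r$, formulas (17)–(19) give
$$\zeta\sim-\frac{\kappa}{\sqrt2}\,r^{\kappa-1/2},\qquad|w_1(r)|\asymp\sqrt r\,E^*(r).$$
For large $r$, every solution has the form $\tilde y=y_{0-}+\sum c_\omega w_\omega$. By (4),
$$\frac{\tilde y(r)-S_N(r)}{w_1(r)}=h(r^\kappa)+\frac{\kappa+o(1)}{\sqrt{2\pi}}\,r^{\kappa-1/2},\qquad h(u)=\sum_\omega c_\omega e^{i(\omega-1)u}-\frac12.$$
A finite exponential sum either does not tend to zero as $u\to+\infty$, or decays exponentially. In either case the right side is not $o(r^{\kappa-1/2})$. Since $N\sim r$, this proves (b). ∎

## 8. Differential transcendence

### Proof of Corollary 6

Put $t=1/x$. The gaps are bounded by (3). The growth statement follows from (2) and Stirling's formula, with $s=1/k$ and $\mu=(kA)^{-1/k}$.

Suppose the $a_n$ are algebraic and the series satisfies an equation over $\mathbb C(x)$. Clear denominators and expand the coefficients in a basis of $\mathbb C$ over $\overline{\mathbb Q}$. This gives a nonzero equation over $\overline{\mathbb Q}(x)$.

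Carry out §3.1 over this field. Then $\hat B$ has algebraic coefficients. By Fact A, the $\beta_j$ and the coefficients of the $q_j$ are algebraic. So are $A$, $e^{id_j}$, the Taylor coefficients of $z(\varepsilon)$, and hence the coefficients of $P_j$. Taking real parts completes the proof. ∎

We shall use the following consequence.

> **(∗)** Suppose $|a_n|\sim C\,n!\,\mu^nn^\alpha(\log n)^\gamma$, with $C,\mu>0$, $\alpha\in\mathbb R$ and $\gamma\in\mathbb R\setminus\mathbb Z_{\ge0}$. Then $\sum a_nt^n$ is differentially transcendental over $\mathbb C(\{t\})$.

Indeed, the ratio of $|a_n|$ to any scale in Corollary 6 then tends to $0$ or $\infty$.

### Proof of Corollary 7(b)

Singularity analysis [FS, §VI.2] gives
$$|b_n|\sim C\,n!\,n^{-\operatorname{Re}\xi-1}(\log n)^\gamma,\qquad C>0.$$
Here $\gamma=-a$ if $\xi\notin\mathbb Z_{\ge0}$, and $\gamma=-a-1$ otherwise. In both cases (∗) applies. ∎

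### Proof of Corollary 7(a)

The numbers $n^{n-1}$ have asymptotics of the permitted form, so we apply (∗) to the series in their Stokes jump.

Suppose that $\hat y=\sum n^{n-1}x^{-n-1}$ is differentially algebraic over $K$, with minimal equation $F_0=0$. Its Borel transform is the tree function $T(\xi)=\sum n^{n-1}\xi^n/n!$, which satisfies $Te^{-T}=\xi$. This function is holomorphic off $[1/e,\infty)$ and grows logarithmically.

Put $\xi=(1-z)/e$. The two branches meeting at $\xi=1/e$ are the solutions $T_\pm=1\pm\sqrt{2z}+\cdots$ of
$$T-1-\log T=\log\frac1{1-z}.\tag{21}$$
Write $T_+-T_-=\sum c_nz^{n+1/2}$. By Watson's lemma, the difference of the lateral Borel sums of $\hat y$ is asymptotic to a nonzero multiple of $e^{-x/e}x^{-3/2}\hat u$, where
$$\hat u=\sum_{n\ge0}g_n\,\Gamma(n+\tfrac12)(-e)^nx^{-n},\qquad g_n=(n+\tfrac12)c_n.$$

Both lateral sums solve $F_0=0$. Subtracting the two equations shows that $e^{-x/e}x^{-3/2}\hat u$ formally solves the linearization of $F_0$ at $\hat y$. This linearization is nonzero, because the separant is nonzero. Its coefficients lie in the differential field generated by $\hat y$, which has finite transcendence degree over $K$. Hence $\hat u$ is differentially algebraic over $K$.

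Differentiating (21) gives
$$g(z):=\sum g_nz^n=\sqrt z\,(T_+-T_-)'=\frac{\sqrt z}{1-z}\Big(\frac1{T_+-1}-\frac1{T_--1}\Big).$$
The branches of the inverse of $Te^{-T}$ have no finite singular points other than $0$ and $1/e$. So $g$ is holomorphic on $\mathbb C\setminus[1,\infty)$. As $z\to1$ in this domain, (21) gives $T_-=O(1-z)$ and $T_+\sim\log\frac1{1-z}$. Thus
$$g(z)-\frac1{1-z}\sim\frac1{(1-z)\log\frac1{1-z}}.$$
The Flajolet–Odlyzko transfer theorem [FS, §VI.3] yields $g_n-1\sim1/\log n$.

The series $\sum\Gamma(n+\frac12)(-e)^nx^{-n}$ satisfies a linear differential equation over $\mathbb C(x)$. Subtracting it from $\hat u$ leaves a series that is differentially algebraic over $K$ and has coefficients asymptotic to
$$\frac{\Gamma(n+\frac12)(-e)^n}{\log n}.$$
This contradicts (∗). ∎
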